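\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{url,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\epsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Nm}{Nm}
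\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[A Secondary Term for Quartic $D_4$-Fields]{A Secondary Term in the Count of Quartic $D_4$-Fields by Discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cohen, Diaz y Diaz and Olivier showed that the number of quartic $D_4$-fields of absolute discriminant at most $X$ is asymptotic to $CX$, and conjectured that the error is $O(X^{1/2+\eps})$. We prove this conjecture and find the next term. It has order $X^{1/2}(\log X)^2$ and is asymptotic to $-4/3$ times the number of biquadratic fields. For fields of negative discriminant the secondary term has order $X^{1/2}\log X$.

The remaining error is smaller than $X^{1/2}$ by any power of $\log X$, and a zero-free half-plane for Dirichlet $L$-functions turns this into a power saving. The main ingredient is a mean square estimate for a first moment of quadratic $L$-functions which saves a power of the conductor at every height.
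\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For a transitive permutation group $G$ of degree $n$, let $N(G;X)$ be the number of isomorphism classes of number fields of degree $n$ with Galois group $G$ and absolute discriminant at most $X$. For $D_4\subset S_4$, Cohen, Diaz y Diaz and Olivier \cite{CDO02} proved that
\begin{equation}\label{eq:CDO}
    N(D_4;X) = CX + O(X^{3/4+\eps}),\qquad C=\frac12\sum_{[k:\Q]=2}\frac{\Res_{s=1}\zeta_k(s)}{2^{r_2(k)}\Delta_k^2\,\zeta_k(2)},
\end{equation}
where $\Delta_k$ is the discriminant of $k$. After extensive computations they conjectured that the error is $O(X^{1/2+\eps})$, and they raised the possibility of a secondary term; see \cite{CDO06} and \cite[Section 1]{MT}.

The purpose of this paper is to settle both questions. Put
\[
    \fS := \prod_p \left(1+\frac3p\right)\left(1-\frac1p\right)^3 .
\]

\begin{theorem}\label{thm:main}
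    There is a real polynomial $P$ of degree $2$, with leading coefficient $-\frac{23}{720}\fS$, such that for every fixed $J>0$ and all $X\ge 2$
    \[
        N(D_4;X) = CX + X^{1/2}P(\log X) + O_J\left(X^{1/2}(\log X)^{-J}\right).
    \]
\end{theorem}

The best previous error term we know of is $O(X^{5/8+\eps})$, due to McGown and Tucker \cite{MT}. Alberts and Bucur \cite{AB} obtained $O(X^{15/22+\eps})$ from a general method based on multiple Dirichlet series. A secondary term was known for the ordering by Artin conductor, where it has size $X$ against a main term of size $X\log X$ \cite{Fri}.

\subsection{Comparison with biquadratic fields}

Baily \cite{Bai} determined the growth of $N(V_4;X)$, which is $D X^{1/2}(\log X)^2$ with $D=\frac{23}{960}\fS$ (see also \cite{CDO06}). Theorem \ref{thm:main} therefore gives
\[
    CX-N(D_4;X)\sim \tfrac43\, N(V_4;X).
\]
One counts $D_4$-fields by counting quadratic extensions of quadratic fields and then removing the Galois ones. McGown and Tucker \cite[Remark 1]{MT} observed that an error term $O(X^{1/2}\log X)$ in the first count would produce the coefficient $-\frac32$. We show that this error term does not hold. The first count has a secondary term $\frac13 DX^{1/2}(\log X)^2$ of its own, and this changes $-\frac32$ to $-\frac43$.

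\subsection{A power saving}

The proof of Theorem \ref{thm:main} uses only the classical zero-free region and Siegel's theorem. A wider region gives more.

\begin{theorem}\label{thm:power}
    Suppose that for some $\Theta<1$ no Dirichlet $L$-function of a real character vanishes in $\re s>\Theta$. Then there is a $\delta=\delta(\Theta)>0$ such that
    \[
        N(D_4;X) = CX + X^{1/2}P(\log X) + O\left(X^{1/2-\delta}\right).
    \]
    If $\Theta=7/8$, one may take $\delta=10^{-6}$.
\end{theorem}

The hypothesis with $\Theta=7/8$ is part of the main theorem of the recent preprint \cite{OAI}. Nothing else in this paper relies on that work. We have not optimized $\delta$.

\subsection{The sign of the discriminant}

Let $N^-(D_4;X)$ count only the fields of negative discriminant. Let $C^-$ be half of the contribution of the real fields $k$ to $C$.

\begin{theorem}\label{thm:negative}
    There is a real polynomial $P^-$ of degree $1$, with leading coefficient $-\frac{23\pi}{2880}\fS$, such that Theorems \ref{thm:main} and \ref{thm:power} hold with $N^-$, $C^-$, $P^-$ in place of $N$, $C$, $P$.
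\end{theorem}

Thus the whole term of order $X^{1/2}(\log X)^2$ comes from fields of positive discriminant.

\begin{remark}
    We do not separate totally real from totally complex fields. That requires ray class characters which are not genus characters \cite{Coh03}, and our estimates do not cover them.
\end{remark}

\section{An Expansion with Free Parameters}

\subsection{Notation}

We write $s=\sigma+it$ and $\ft=1+|t|$. For $T\ge1$ and $f$ defined on a given vertical line, put
\[
    \|f\|_T := \left(\frac1T\int_{-T}^T|f(\sigma+it)|^2dt\right)^{1/2}.
\]
The number $\eps>0$ is arbitrarily small and $J$ is arbitrarily large. Both may change from line to line, and implied constants may depend on them. We take $X$ large and set
\[
    \cL:=\log X,\qquad \sigma_0:=\tfrac12+\cL^{-1},\qquad \cS:=\{s: |\sigma-\tfrac12|\le \tfrac1{30}\}.
\]
We write $\cX(R)$ for the set of primitive real Dirichlet characters of conductor at most $R$, including the trivial one, and $\zeta_{\rm odd}(s):=(1-2^{-s})\zeta(s)$.

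A \emph{tower} is a pair $(k,\psi)$, where $k$ is a quadratic field and $\psi$ is an id\`ele class character of $k$ with $\psi^2=1$. Its discriminant is $\Delta_k^2\Nm\ff(\psi)$, where $\ff(\psi)$ is the finite part of the conductor. The tower is \emph{negative} if $\psi$ is ramified at exactly one real place. Let $\cN(X)$ count the towers of discriminant at most $X$, and let $\cN^-(X)$ count the negative ones. A nontrivial $\psi$ cuts out a quartic field, so as in \cite{CDO02} we have
\begin{equation}\label{eq:towers}
\begin{split}
    \cN(X)&=2N(D_4;X)+3N(V_4;X)+N(C_4;X)+N(C_2;X^{1/2}),\\
    \cN^-(X)&=2N^-(D_4;X).
\end{split}
\end{equation}

\subsection{The main theorem for towers}

Let $Q\ge32$ be a power of $2$. We call $\eta\in[1/Q,1/30]$ \emph{admissible for $Q$} if
\[
    |L(2s,\chi)|^{-1}\le Q\qquad\text{whenever }\chi\in\cX(Q^3),\ \sigma\ge\tfrac12-\eta,\ |t|\le Q^9 .
\]

\begin{theorem}\label{thm:towers}
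    There are real polynomials
    \[
        \cP(x)=\tfrac{23}{2880}\fS x^2+\cdots,\qquad \cP^-(x)=-\tfrac{23\pi}{1440}\fS x+\cdots
    \]
    of degrees $2$ and $1$ with the following property. If $Q\le X^{1/20}$ and $\eta$ is admissible for $Q$, then
    \[
        \cN(X)=2CX+X^{1/2}\cP(\log X)+O(X^{1/2}\cE),\qquad \cE:=\cL^5Q^{-1/400}+Q^{12}X^{-\eta}+X^{-1/70},
    \]
    with an absolute implied constant. The same holds for $\cN^-$ with $C^-$ and $\cP^-$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:power} and \ref{thm:negative}]
    We first recall the abelian terms in \eqref{eq:towers}. We have $N(C_2;X^{1/2})=\zeta(2)^{-1}X^{1/2}+O(X^{1/4})$, and $N(C_4;X)$ is a constant times $X^{1/2}$ up to $O(X^{1/3})$ \cite[Corollary 1.2]{Alb}. By the conductor-discriminant formula, the homomorphisms ${\rm Gal}(\overline\Q/\Q)\to V_4$ have generating series
    \begin{equation}\label{eq:V4}
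        V_2(s)\prod_{p>2}(1+3p^{-2s}),\qquad V_2(s):=1+3\cdot2^{-4s}+6\cdot 2^{-6s}+6\cdot2^{-8s}.
    \end{equation}
    This is $\zeta(2s)^3$ times a series that converges absolutely for $\sigma>1/4$. The elementary estimate for the ternary divisor function then gives $N(V_4;X)=X^{1/2}P_V(\log X)+O(X^{1/3+\eps})$, where $P_V(x)=\frac{23}{960}\fS x^2+\cdots$. Since $\frac12(\frac{23}{2880}-\frac{3\cdot 23}{960})=-\frac{23}{720}$, it remains to choose $Q$ and $\eta$.

    Let $\chi$ be a real character of conductor $q$ and put $q^*=q(2+|\im z|)$. The classical zero-free region and Siegel's theorem give $L(z,\chi)^{-1}\ll (q^*)^\eps$ for $\re z\ge1-c_\eps(q^*)^{-\eps}$ \cite[Chapters 6 and 11]{MV}. Hence $\eta=\cL^{-1/2}$ is admissible for $Q\asymp\cL^{400(J+5)}$ once $X$ is large, and then $\cE\ll\cL^{-J}$.

    Under the hypothesis of Theorem \ref{thm:power}, the same bound for $L(z,\chi)^{-1}$ holds for $\re z\ge\Theta+\eps$, by the Borel--Carath\'eodory and three circles theorems (as in \cite[Section 14.2]{Tit}). Hence $\eta=\min\{\frac1{30},\frac{1-\Theta}4\}$ is admissible for $Q\asymp X^{\eta/13}$, and then $\cE\ll\cL^5X^{-\eta/5200}$. For $\Theta=7/8$ we have $\eta=1/32$.
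\end{proof}

\subsection{Summary of the proof of Theorem \ref{thm:towers}}

Genus theory writes the generating series of towers essentially as
\[
    \sum_{a,b}\frac{L(s,\chi_a)L(s,\chi_b)}{(ab)^{2s}\,\zeta(2s)L(2s,\chi_a\chi_b)},
\]
where $\chi_a,\chi_b$ are real characters (Section \ref{sec:series}). This converges absolutely for $\sigma>1/2$. To go further we evaluate the sum over $a\asymp A$ at height $t\asymp T$, with an error that saves a power of $A$ in mean square (Section \ref{sec:moments}). The usual first moment argument does this when $T$ is somewhat smaller than $A$, and the oscillation of $a^{-2it}$ does it when $T$ is somewhat larger. For $T\approx A$ neither gives a saving. There we localize $a$ to short intervals, which leads to sums of $\chi_a(n)\chi_{a'}(n+h)$ that are within reach of Burgess's bound.

The main terms of these first moments combine to a function with a pole of order at most $3$ at $s=1/2$ (Section \ref{sec:polar}). In Section \ref{sec:unsmoothing} we recover the sharp count. As in Alberts's Tauberian theorem \cite{Alb}, this step uses monotonicity together with bounds for vertical integrals, some of which keep the twist $X^{it}$, in place of pointwise bounds. The leading coefficients are computed in Section \ref{sec:constants}.

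\section{The Generating Series}\label{sec:series}

A \emph{type} is a pair $\tau=(\nu,j)$ with $\nu\in\{\pm1,\pm2\}$ and $j\in\{1,3,5,7\}$. Let $\cA_\tau$ be the set of positive squarefree $a\equiv j\pmod 8$. For $a\in\cA_\tau$ let $\chi_a$ be the primitive character attached to $\Q(\sqrt{\nu a})$. Every primitive real character arises exactly once in this way. The conductor of $\chi_a$ is $q_\tau a$ with $q_\tau\in\{1,4,8\}$, and $\chi_a(n)=\leg{\nu a}{n}$ for odd $n>0$.

A type is the same thing as a sign ${\rm sgn}\,\nu=\chi_a(-1)$ together with a class $\xi=\nu j\in\Q_2^\times/\Q_2^{\times2}$. Both $q_\tau$ and $\tau(2):=\chi_a(2)$ depend only on $\xi$. Objects attached to a second type $\tau'$ carry a prime. Define
\begin{gather*}
    G(z,\chi):=\prod_{p>2}(1-p^{-z})(1-\chi(p)p^{-z}),\\
    F_{\tau,\tau'}(s):=\sum_{\substack{a\in\cA_\tau,\ b\in\cA_{\tau'}\\ (a,b)=1,\ \chi_a\ne\chi'_b}}(ab)^{-2s}L(s,\chi_a)L(s,\chi'_b)\,G(2s,\chi_a\chi'_b).
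\end{gather*}
Let $\Phi(s)$ and $\Phi^-(s)$ be the Dirichlet series with summatory functions $\cN$ and $\cN^-$. The reduction to genus characters in the next result is due to Cohen, Diaz y Diaz and Olivier \cite{CDO02}. We derive the form we need by Poisson summation, in the manner of \cite{FLN}.

\begin{proposition}\label{prop:series}
    For $\sigma>1$, each of $\Phi(s)$ and $\Phi^-(s)$ equals $\sum_{\tau,\tau'}w_{\tau,\tau'}(s)F_{\tau,\tau'}(s)$, where
    \[
        w_{\tau,\tau'}(s)=\tfrac12\,\omega_\infty\,\omega_2(\xi,\xi';s)\,(1-\tau(2)2^{-s})(1-\tau'(2)2^{-s}).
    \]
    Here $\omega_2(\xi,\xi';s)$ is a real polynomial in $2^{-s}$ with $\sum_{\xi,\xi'}\omega_2(\xi,\xi';\frac12)=23$, and $\omega_\infty$ depends on the two signs as follows:
    \[
    \begin{array}{c|cccc}
        &(+,+)&(+,-)&(-,+)&(-,-)\\ \hline
        \Phi&1&1/2&1/2&0\\
        \Phi^-&1/2&0&0&-1/2
    \end{array}
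    \]
\end{proposition}

\begin{proof}
    Fix $k$. For $\alpha\in k^\times$ and a finite place $v$, put
    \[
        \widehat f_v(\alpha)=\frac12\sum_{\psi_v}\psi_v(\alpha)\Nm\ff(\psi_v)^{-s},\qquad \widehat f_\infty(\alpha)=2^{-r_1(k)-r_2(k)}\sum_{\psi_\infty}\psi_\infty(\alpha).
    \]
    The sums run over the characters of $k_v^\times$ and $(k\otimes\mathbb R)^\times$ of order dividing $2$. For $\Phi^-$ we keep only those $\psi_\infty$ that are nontrivial at exactly one real place.

    Let $S$ be a finite set of places, containing the infinite ones, with trivial $S$-class group. The $\psi$ unramified outside $S$ are the characters of $\prod_{v\in S}k_v^\times/k_v^{\times2}$ that are trivial on $\mathcal O_S^\times/\mathcal O_S^{\times2}$, a group of order $2^{|S|}$. Detecting this by orthogonality and letting $S$ grow, we find
    \begin{equation}\label{eq:poisson}
        \sum_\psi\Nm\ff(\psi)^{-s}=\sum_{\alpha\in k^\times/k^{\times2}}\widehat f_\infty(\alpha)\prod_{v\nmid\infty}\widehat f_v(\alpha).
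    \end{equation}
    Twisting $\psi_v$ by the unramified quadratic character shows that $\widehat f_v(\alpha)=0$ when $v(\alpha)$ is odd. So only finitely many $\alpha$ contribute, which justifies the limit. In both cases $\widehat f_\infty(\alpha)=0$ if $\Nm\alpha<0$. Hence every contributing $\alpha$ has $\Nm\alpha=c^2$ for some $c\in\Q$ with $\alpha+c\ne0$. Then $(\alpha+c)^2=\alpha({\rm Tr}\,\alpha+2c)$ shows that $\alpha\in\Q^\times k^{\times2}$.

    A pair $(k,\alpha)$ with $\alpha\in\Q^\times k^{\times 2}/k^{\times2}$ corresponds to exactly two ordered pairs $(\chi_a,\chi'_b)$ of distinct characters, through $k=\Q(\sqrt{\nu\nu'ab})$ and $\alpha=\nu a$. The valuation of $\alpha$ is even at every odd place if and only if $(a,b)=1$. In that case the odd part of $|\Delta_k|$ is $ab$. Moreover, for odd $v$ we have $\widehat f_v(\alpha)=1+\chi_\alpha(v)\Nm v^{-s}$, where $\chi_\alpha$ is the character of $k(\sqrt\alpha)/k$. These are the odd Euler factors of $L(s,\chi_a)L(s,\chi'_b)/\zeta_k(2s)$. The values of $\widehat f_\infty(\alpha)$ are those in the table. This proves the formula with
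    \[
        \omega_2(\xi,\xi';s)=\Delta^{-2s}\prod_{v\mid 2}\widehat f_v(\xi),
    \]
    where $\Delta$ is the $2$-part of $|\Delta_k|$. This depends only on $\xi$ and on the algebra $k_2=k\otimes\Q_2$, which is determined by $\xi\xi'$.

    Finally, fix $k_2$, with associated character $\phi_0$ of $\Q_2^\times$, and sum over the eight classes $\xi$. This keeps only the characters of $k_2^\times$ of order dividing $2$ that are trivial on $\Q_2^\times$. By Hilbert 90 these are the characters $\phi\circ\Nm$ with $\phi^2=1$. Each comes from two $\phi$ if $k_2$ is a field and from one otherwise. Also $\Delta^2\Nm\ff(\phi\circ\Nm)=\ff(\phi_0)\ff(\phi)\ff(\phi\phi_0)$. Therefore
    \[
        \sum_{\xi,\xi'}\omega_2(\xi,\xi';s)=2\sum_{\phi_0,\phi}\big(\ff(\phi_0)\ff(\phi)\ff(\phi\phi_0)\big)^{-s}=8V_2(s),
    \]
    with $V_2$ as in \eqref{eq:V4}, and $V_2(\frac12)=\frac{23}8$.
\end{proof}

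\section{Mean Values of Quadratic $L$-functions}\label{sec:moments}

\subsection{Standard estimates}

We use the mean value theorem for Dirichlet polynomials \cite[Chapter 9]{IK},
\begin{equation}\label{eq:MVT}
    \int_{-T}^T\Big|\sum_nc_nn^{-it}\Big|^2dt\ll\sum_n|c_n|^2(T+n),
\end{equation}
and Heath-Brown's large sieve \cite[Corollary 2]{HB},
\begin{equation}\label{eq:HB}
    \sum_{\chi\in\cX(R)}\Big|\sum_{n\le N}c_n\chi(n)\Big|^2\ll(RN)^\eps(R+N)\sum_{n_1n_2=\square}|c_{n_1}c_{n_2}|.
\end{equation}
By the classical large sieve, the left side of \eqref{eq:HB} is also $\ll(R^2+N)\sum|c_n|^2$. For a nonprincipal character $\chi$ modulo $q$, Burgess's bound \cite{Bur} gives
\begin{equation}\label{eq:Burgess}
    \sum_{x<n\le x+N}\chi(n)\ll N^{1/2}q^{3/16+\eps}.
\end{equation}
For distinct primitive $\chi_1,\chi_2$ whose conductors have product $q$, and for $y\ge q$, Friedlander and Iwaniec \cite[Proposition 1.1]{FI} give
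\begin{equation}\label{eq:FI}
    \sum_{n_1n_2\le y}\chi_1(n_1)\chi_2(n_2)-\Res_{s=1}L(s,\chi_1)L(s,\chi_2)\frac{y^s}{s}\ll q^{1/3}y^{1/3+\eps}.
\end{equation}

Let $\chi\ne1$ be primitive and real of conductor $q$. Put $\Gamma_\chi(s)=\pi^{-s/2}\Gamma(\frac{s+\mathfrak a}2)$, where $\mathfrak a\in\{0,1\}$ and $\chi(-1)=(-1)^{\mathfrak a}$. For $\frac7{15}\le\sigma\le2$ and $c>\max\{\sigma,1-\sigma\}$, the approximate functional equation \cite[Theorem 5.3]{IK} reads
\begin{equation}\label{eq:AFE}
\begin{split}
    L(s,\chi)&=\frac1{2\pi i}\int_{(c)}q^{(z-s)/2}K(s,z)L(z,\chi)\,dz,\\
    K(s,z)&:=\frac{\Gamma_\chi(z)}{\Gamma_\chi(s)}\left(\frac{e^{(z-s)^2}}{z-s}+\frac{e^{(z-1+s)^2}}{z-1+s}\right).
\end{split}
\end{equation}
Note that $K(s,\frac12)=0$ for $s\ne\frac12$. Suppose that $\re z\in[\eps,J]$ is at distance at least $\eps$ from $\sigma$ and $1-\sigma$. By Stirling's formula, the two terms of $K(s,z)$ are
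\begin{equation}\label{eq:K}
    \ll\ft^{(\re z-\sigma)/2}e^{-y^2/2},\qquad\text{where }\im z=t+y\text{ and }\im z=-t+y\text{ respectively.}
\end{equation}
Let $q\le R$ and $|t|\le T$. Expand $L(z,\chi)$ on a line far to the right. The terms with $n>N_0:=(RT)^{1/2+\eps}$ contribute $O((RT)^{-J})$, and in the others we may return to $c=\max\{\sigma,1-\sigma\}+\eps$. So \eqref{eq:AFE} holds on this line, up to $O((RT)^{-J})$, with $L(z,\chi)$ replaced by $\sum_{n\le N_0}\chi(n)n^{-z}$. We call this the \emph{truncated form} of \eqref{eq:AFE}.

\begin{lemma}\label{lem:standard}
    Let $R,T\ge1$.
    \begin{enumerate}[(a)]
        \item If $\frac7{15}\le\sigma\le2$ and $|s-1|\ge\frac14$, then $\sum_{\chi\in\cX(R)}|L(s,\chi)|^2\ll R^{\max\{1,2-2\sigma\}+\eps}\,\ft$.
        \item If $\frac12\le\sigma\le\frac34$, then $\sum_{\chi\in\cX(R)}\|L(\cdot,\chi)\|_T^2\ll R(RT)^\eps$.
        \item If $\frac12\le\sigma\le\frac34$ and $\chi\in\cX(R)$, then $\|L(\cdot,\chi)^2\|_T^2\ll R(RT)^\eps$.
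    \end{enumerate}
\end{lemma}

\begin{proof}
    These bounds are well known; (b) goes back to Jutila \cite{Jut75}. For $\chi=1$ they are classical. For $\chi\neq1$ use the truncated form of \eqref{eq:AFE} and \eqref{eq:K}. Then \eqref{eq:HB} gives (a), and it gives (b) when $T\le R$. When $T>R$ we have $N_0\le T^{1+\eps}$, and (b) follows from \eqref{eq:MVT}. For (c), apply \eqref{eq:MVT} to the square of the Dirichlet polynomial.
\end{proof}

\subsection{A twisted first moment}

Fix a smooth real function $W_0$ on $[0,\infty)$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $W(x)=W_0(x)-W_0(2x)$. From now on $A$ and $B$ range over $1,2,4,\dots$, so that $\sum_AW(x/A)=1$ for $x\ge1$. The Mellin transforms $\widetilde W$ and $\widetilde W_0$ decay rapidly in vertical strips. The first is entire, and the second has only a simple pole at $0$, with residue $1$.

Fix a type $\tau$ and odd squarefree integers $m,\ell\ge1$. Define
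\[
    Z_A(s):=\sum_{a\in\cA_\tau,\ \ell\mid a}\chi_a(m)W(a/A)a^{-2s}L(s,\chi_a).
\]
Put $r(z):=0$ if $(m,\ell)>1$, and otherwise
\begin{equation}\label{eq:r}
    r(z):=\frac{\zeta_{\rm odd}(2z)}{\pi^2(1-\tau(2)2^{-z})}\prod_{p\mid\ell}\frac{1-p^{-2z}}{p+1}\prod_{p\mid m}\frac{p^{1-z}}{p+1}\prod_{p\nmid2m\ell}\left(1-\frac{p^{-2z}}{p+1}\right).
\end{equation}
This is meromorphic for $\re z>0$, and $r(z)\ll|\zeta(2z)|m^{-\re z}\ell^{-1+\eps}$ for $\re z\ge\eps$. Let $\gamma(s):=q_\tau^{1/2-s}\Gamma_{\chi_a}(1-s)/\Gamma_{\chi_a}(s)$, which depends only on $\tau$. The expected main term of $Z_A$ and the corresponding error are
\begin{align*}
    M_A(s)&:=A^{1-2s}\widetilde W(1-2s)r(s)+A^{3/2-3s}\widetilde W(\tfrac32-3s)\gamma(s)r(1-s),\\
    E_A(s)&:=Z_A(s)-M_A(s).
\end{align*}
Since $\gamma(\frac12)=1$, the two poles at $s=\frac12$ cancel, and $M_A$ is holomorphic in $\cS$. We bound $Z_A$ by Cauchy's inequality and Lemma \ref{lem:standard}, using that there are $O(A/\ell)$ terms. We bound $M_A$ directly, using the maximum principle in $|s-\frac12|\le\frac1{30}$. This gives
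\begin{align}
    Z_A&\ll\ell^{-1/2}A^{1/10+\eps}\ft^{1/2},& M_A&\ll\ell^{-1+\eps}m^{-7/15}A^{1/10}\ft^{-J}&&(s\in\cS),\label{eq:trivS}\\
    \|Z_A\|_T&\ll\ell^{-1/2}(AT)^\eps,& M_A&\ll\cL\,\ell^{-1+\eps}m^{-7/15}A^{-2/\cL}\ft^{-J}&&(\sigma=\sigma_0).\label{eq:triv0}
\end{align}

The next lemma is a variant of the first moment computations of Jutila \cite{Jut81} and of Goldfeld and Hoffstein \cite{GH}.

\begin{lemma}\label{lem:first}
    Let $A\ge4$.
    \begin{enumerate}[(a)]
        \item In $\cS$ we have $E_A(s)\ll(m/\ell)^{1/2}(m\ell)^\eps A^{-1/6+\eps}\,\ft$.
        \item For $\frac12\le\sigma\le\frac8{15}$ we have $\|E_A\|_T\ll(m/\ell)^{1/2}(T/A)^{1/4}(m\ell AT)^\eps$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    We may assume $s\ne\frac12$. Write $u=(z-5s)/2$. By \eqref{eq:AFE} and Mellin inversion,
    \begin{equation}\label{eq:double}
        Z_A(s)=\frac1{(2\pi i)^2}\int_{(2)}\int_{(2)}q_\tau^{(z-s)/2}K(s,z)A^{w+u}\widetilde W(w+u)\sum_{n\ge1}\frac{\cD_n(w)}{n^z}\,dw\,dz,
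    \end{equation}
    where $\cD_n(w)=\sum_{a\in\cA_\tau,\,\ell\mid a}\chi_a(mn)a^{-w}$. Write $n=2^in'$ with $n'$ odd. Then
    \[
        \cD_n(w)=\frac{\tau(2)^i}4\leg{\nu}{mn'}\sum_{\vartheta\bmod 8}\vartheta(j)\,\theta(\ell)\ell^{-w}\prod_{p\nmid\ell}(1+\theta(p)p^{-w}),\qquad\theta:=\vartheta\cdot\leg{\cdot}{mn'}.
    \]
    Apart from factors at $p\mid2\ell mn$, the product is $L(w,\theta^*)/\zeta(2w)$, where $\theta^*$ is the primitive character inducing $\theta$. So $\cD_n$ is holomorphic for $\re w>\frac12$, except for a simple pole at $w=1$ when $mn'$ is a square prime to $\ell$. The residue there is
    \[
        \frac{\tau(2)^i}{\pi^2}\prod_{p\mid\ell}\frac1{p+1}\prod_{p\mid mn'}\frac p{p+1}.
    \]
    Summing over $n=2^imn_1^2$ with $(n_1,2\ell)=1$ gives $\sum_nn^{-z}\Res_{w=1}\cD_n(w)=r(z)$.

    Move the $w$-integral in \eqref{eq:double} to $\re w=\frac12+\eps$. The residues contribute
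    \[
        \frac1{2\pi i}\int_{(2)}q_\tau^{(z-s)/2}K(s,z)A^{1+u}\widetilde W(1+u)r(z)\,dz .
    \]
    Here we move to $\re z=\eps$. The pole of $r$ at $z=\frac12$ is cancelled by the zero of $K$. The poles at $z=s$ and $z=1-s$ give exactly $M_A(s)$. The new integral is $O(\ell^{-1+\eps}A^{1-5\sigma/2+\eps})$ uniformly in $t$, by \eqref{eq:K} and the decay of $\widetilde W$. This is acceptable in both (a) and (b).

    In the remaining double integral we move to $\re z=1+2\eps$. By \eqref{eq:K}, it is at most a constant times $A^{1-5\sigma/2+2\eps}\ft^{(1-\sigma)/2+\eps}$ times
    \begin{equation}\label{eq:rest}
        \sum_{\lambda\in\{2,3\}}\iint\frac{e^{-y_1^2/2}}{(1+|y_2|)^{J}}\sum_{n\ge1}\frac{|\cD_n(\frac12+\eps+i(\lambda t+y_2-y_1/2))|}{n^{1+2\eps}}\,dy_1\,dy_2 .
    \end{equation}
    On this line $\cD_n(w)\ll\ell^{-1/2}(\ell mn)^{\eps}\sum_\vartheta|L(w,\theta^*)|$. Write $n=n_0n_1^2$ with $n_0$ squarefree. The characters $\theta^*$ do not depend on $n_1$, they have conductor at most $8mn_0$, and each arises from $O(1)$ values of $n_0$. Split $n_0$ into dyadic ranges and apply Cauchy's inequality. Lemma \ref{lem:standard}(a), used with a smaller $\eps$, shows that the sum over $n$ converges (which justifies the last shift) and that \eqref{eq:rest} is $\ll(m/\ell)^{1/2}(m\ell)^\eps\ft^{1/2}$. In the same way, Minkowski's inequality and Lemma \ref{lem:standard}(b) show that \eqref{eq:rest} has $\|\cdot\|_T$-norm $\ll(m/\ell)^{1/2}(m\ell T)^\eps$. Since $1-5\sigma/2\le-1/6$ in $\cS$, and $1-5\sigma/2\le-1/4$ for $\sigma\ge\frac12$, both claims follow.
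\end{proof}

\subsection{Large heights}

Lemma \ref{lem:first}(b) saves nothing once $T\ge A$. At $T=A$ it corresponds to Blomer's subconvex bound \cite{Blo} for the double Dirichlet series of quadratic characters. The following estimate goes beyond this in mean square.

\begin{proposition}\label{prop:large}
    Let $A\ge4$, $T\ge A^{39/40}$ and $\frac12\le\sigma\le\frac8{15}$. For any complex numbers $\alpha_a$ supported on $\cA_\tau\cap[A/2,2A]$,
    \[
        \Big\|\sum_a\alpha_aa^{-2s}L(s,\chi_a)\Big\|_T^2\ll(AT)^\eps A^{-1-1/80}\sum_a|\alpha_a|^2 .
    \]
\end{proposition}

\begin{proof}
    Use the truncated form of \eqref{eq:AFE} with $R=16A$. For the two terms of $K$ put $\im z=\pm t+y$ as in \eqref{eq:K}. Then $a^{-2s+(z-s)/2}n^{-z}$ depends on $t$ through $(a^2n)^{-it}$ or $(a^{-3}n)^{it}$. The remaining power of $a$ is $O(A^{-1+\eps})$ and can be absorbed into $\alpha_a$. By Minkowski's inequality and a dyadic subdivision, it suffices to prove
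    \begin{equation}\label{eq:core}
        \frac1T\int_{-T}^T\Big|\sum_a\alpha_a\sum_{n\in I}\frac{\chi_a(n)}{n^{\beta}}(a^\lambda n)^{it}\Big|^2dt\ll|\beta|(AT)^\eps A^{1-1/80}\sum_a|\alpha_a|^2
    \end{equation}
    for $\lambda\in\{2,-3\}$, for $\re\beta\ge\frac12$, and for intervals $I\subseteq[N,2N]$ with $1\le N\ll(AT)^{1/2+\eps}$.

    Put $H_0=A^{1/20}$. Split the range of $a$ into $O(A/H_0)$ intervals of length $H_0$ and apply Cauchy's inequality. Then majorize the indicator function of $[-T,T]$ by a Fej\'er kernel and expand the square. With $\Lambda(x)=\max\{0,1-|x|\}$, the left side of \eqref{eq:core} is
    \begin{gather*}
        \ll\frac A{H_0}\sum_{|a-a'|\le H_0}|\alpha_a\alpha_{a'}|\,|S(a,a')|,\\
        S(a,a'):=\sum_{n,n'\in I}\frac{\chi_a(n)\chi_{a'}(n')}{n^\beta n'^{\bar\beta}}\Lambda\left(T\log\frac{a^\lambda n}{a'^\lambda n'}\right).
    \end{gather*}
    Since $|S(a,a')|=|S(a',a)|$, it is enough to show for each $a$ that
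    \begin{equation}\label{eq:schur}
        \sum_{|a'-a|\le H_0}|S(a,a')|\ll|\beta|(AT)^\eps H_0A^{-1/80}.
    \end{equation}

    The term $a'=a$ is $\ll1+N/T\ll(AT)^\eps A^{1/80}$. For $a'\ne a$ write $n'=n+h$. The terms with $h=0$ contribute $O(1)$ to $S(a,a')$, and they vanish unless $|a-a'|\ll A/T\le A^{1/40}$. As $H_0A^{-1/80}=A^{3/80}$, both contributions are acceptable in \eqref{eq:schur}. It remains to show that the terms with $h\ne0$ contribute $\ll|\beta|(AT)^\eps A^{-1/80}$ to each $S(a,a')$ with $a'\neq a$. The support of $\Lambda$ forces
    \begin{equation}\label{eq:h}
        |h|\ll N\left(\frac{H_0}A+\frac1T\right)\ll NA^{-19/20}.
    \end{equation}

    \emph{The case $T\ge A^{41/40}$.} For fixed $h\ne0$ the function $\log(1+h/n)$ is monotonic in $n$, with derivative of size $|h|/N^2$. So $n$ is confined to an interval of length $O(N^2/(T|h|))$. Estimating trivially, the contribution is
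    \[
        \ll\frac1N\sum_{0<|h|\ll NA^{-19/20}}\left(\frac{N^2}{T|h|}+1\right)\ll\frac NT\log 2N+A^{-19/20}\ll(AT)^\eps A^{-1/80}.
    \]

    \emph{The case $T<A^{41/40}$.} Now $N\ll A^{81/80+\eps}$. Put $f=q_\tau(a,a')$, $a_1=a/(a,a')$ and $a_2=a'/(a,a')$. Then $f\le8H_0$, because $(a,a')$ divides $a-a'\ne0$. The numbers $f,a_1,a_2$ are pairwise coprime, and $a_1a_2>1$ is odd and squarefree. The character $\chi_a$ is a character modulo $f$ times $\leg{\cdot}{a_1}$, and similarly for $\chi_{a'}$. On a progression $n=n_0+fx$, the Chinese remainder theorem therefore gives
    \[
        \chi_a(n)\chi_{a'}(n+h)=c_0\leg{x+x_0}{a_1a_2},
    \]
    where $|c_0|\le1$ and $c_0,x_0$ do not depend on $x$. By \eqref{eq:Burgess}, the sum of $\chi_a(n)\chi_{a'}(n+h)$ over any subinterval of $[N,2N]$ is $\ll H_0N^{1/2}A^{3/8+\eps}$. For fixed $h$ the remaining weight has supremum and total variation $O(|\beta|/N)$, because the argument of $\Lambda$ is monotonic in $n$. By partial summation and \eqref{eq:h}, the contribution is
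    \[
        \ll|\beta|\,H_0N^{1/2}A^{3/8-19/20+\eps}\ll|\beta|A^{(8+81+60-152)/160+\eps}=|\beta|A^{-3/160+\eps}.
    \]
    This proves \eqref{eq:schur}.
\end{proof}

\begin{corollary}\label{cor:E}
    On the line $\sigma=\sigma_0$, for all $A\ge4$ and $T\ge1$,
    \[
        \|E_A\|_T\ll\cL\,(m/\ell)^{1/2}A^{-1/160}(m\ell AT)^\eps .
    \]
\end{corollary}

\begin{proof}
    For $T\le A^{39/40}$ this is Lemma \ref{lem:first}(b). For larger $T$, apply Proposition \ref{prop:large} to $Z_A$, for which $\sum|\alpha_a|^2\ll A/\ell$. By \eqref{eq:triv0} we also have $\|M_A\|_T\ll\cL\,\ell^{-1+\eps}T^{-1/2}$.
\end{proof}

\section{The Polar Part and the Remainder}\label{sec:polar}

Fix $\tau,\tau'$ and write $F=F_{\tau,\tau'}$. Let $F_{A,B}$ be the sum defining $F$ with the weight $W(a/A)W(b/B)$ inserted. In this section $m$ and $\ell$ run over odd squarefree integers, and $Z'_B,M'_B,E'_B$ are formed with $\tau'$ and the same $m,\ell$.

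If $\max\{A,B\}\ge4$, the condition $\chi_a\ne\chi'_b$ follows from $(a,b)=1$. Expanding $G$ and detecting coprimality by M\"obius inversion, we then have, for $\sigma>\frac12$,
\[
    F_{A,B}(s)=\frac1{\zeta_{\rm odd}(2s)}\sum_{m,\ell}\frac{\mu(m)\mu(\ell)}{m^{2s}}Z_AZ'_B .
\]
For all $A$ and $B$ define
\begin{gather*}
    \Pi_{A,B}(s):=\frac1{\zeta_{\rm odd}(2s)}\sum_{m,\ell}\frac{\mu(m)\mu(\ell)}{m^{2s}}\left(M_AM'_B+M_AE'_B+E_AM'_B\right),\\
    \cR_{A,B}:=F_{A,B}-\Pi_{A,B},\qquad\Pi:=\sum_{A,B}\Pi_{A,B}.
\end{gather*}

\begin{lemma}\label{lem:polar}
    \begin{enumerate}[(a)]
        \item Each $\zeta_{\rm odd}(2s)\Pi_{A,B}(s)$ is holomorphic and $\ll(AB)^{1/10}\ft^{-J}$ in $\cS$.
        \item On the line $\sigma=\sigma_0$ we have $\sum_{A,B}|\Pi_{A,B}(s)|\ll\cL^5\ft^{-J}$.
        \item The function $\zeta_{\rm odd}(2s)\Pi(s)$ continues to $\cS$. It is holomorphic there except at $s=\frac12$, and it is $\ll(1+|s-\frac12|^{-4})\ft^{-J}$.
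    \end{enumerate}
\end{lemma}

\begin{proof}
    Take the geometric mean of the bounds for $E_A$ given by \eqref{eq:trivS} and by Lemma \ref{lem:first}(a). This gives
    \[
        E_A(s)\ll\ell^{-1/2+\eps}m^{1/4+\eps}A^{-1/30+\eps}\,\ft\qquad(s\in\cS),
    \]
    which for $A<4$ follows from \eqref{eq:trivS} alone. In particular $E_\infty:=\sum_AE_A$ is holomorphic in $\cS$. Each term of $\Pi_{A,B}$ contains a factor $M_A$ or $M'_B$, which supplies the decay in $t$. The sums over $m$ and $\ell$ are dominated by
    \[
        \sum_{m,\ell}m^{-14/15-7/15+1/4+\eps}\ell^{-3/2+\eps}<\infty .
    \]
    This proves (a). It also proves (b), by \eqref{eq:triv0}, $\sum_AA^{-2/\cL}\ll\cL$ and $\zeta_{\rm odd}(2s)^{-1}\ll\cL$.

    For $\re z<0$ we have $\sum_AA^z\widetilde W(z)=-2^{-z}\widetilde W_0(z)$. Hence for $\sigma>\frac12$
    \begin{equation}\label{eq:Minf}
        M_\infty(s):=\sum_AM_A(s)=-2^{2s-1}\widetilde W_0(1-2s)r(s)-2^{3s-3/2}\widetilde W_0(\tfrac32-3s)\gamma(s)r(1-s).
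    \end{equation}
    The right side is meromorphic in $\cS$ and is $\ll\ell^{-1+\eps}m^{-7/15}(1+|s-\frac12|^{-2})\ft^{-J}$. Now (c) follows from
    \begin{equation}\label{eq:Pi}
        \zeta_{\rm odd}(2s)\Pi(s)=\sum_{m,\ell}\frac{\mu(m)\mu(\ell)}{m^{2s}}\left(M_\infty M'_\infty+M_\infty E'_\infty+E_\infty M'_\infty\right).
    \end{equation}
\end{proof}

\begin{lemma}\label{lem:remainder}
    If $\max\{A,B\}\ge4$ and $T\ge1$, then
    \[
        \frac1T\int_{-T}^T|\cR_{A,B}(\sigma_0+it)|\,dt\ll\cL^3\max\{A,B\}^{-1/350}\,T^\eps .
    \]
\end{lemma}

\begin{proof}
    By symmetry we may assume $A\ge B$. Since $\zeta_{\rm odd}(2s)^{-1}\ll\cL$, we must bound the mean absolute value of
    \[
        \zeta_{\rm odd}(2s)\cR_{A,B}(s)=\sum_{m,\ell}\mu(m)\mu(\ell)m^{-2s}E_AE'_B .
    \]
    We split the sum at $m_0=A^{1/160}$.

    First let $m\le m_0$. For $\ell\le2A$, use Cauchy's inequality, Corollary \ref{cor:E} for $E_A$, and \eqref{eq:triv0} for $E'_B$. These terms contribute
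    \[
        \ll\cL^2(AT)^\eps A^{-1/160}\sum_{m\le m_0}m^{-1/2}\sum_{\ell\le2A}\ell^{-1}\ll\cL^2A^{-1/320}(AT)^\eps .
    \]
    For $\ell>2A$ we have $Z_A=Z'_B=0$, so $E_AE'_B=M_AM'_B$. These terms contribute $O(\cL^2A^{-1+\eps})$.

    For $m>m_0$ write $E_AE'_B=Z_AZ'_B-M_AZ'_B-Z_AM'_B+M_AM'_B$. By \eqref{eq:triv0}, the last three terms contribute $\ll\cL^2m_0^{-7/15}(AT)^\eps$. In the first term we sum over $\ell$ to restore the condition $(a,b)=1$. The result is
    \begin{gather*}
        \ll\frac1{AB}\sum_{b\le2B}|L(s,\chi'_b)|\sum_{a\le2A}|L(s,\chi_a)|\,|\Sigma_{a,b}|,\\
        \Sigma_{a,b}:=\sum_{m>m_0}\frac{\mu(m)\chi_a(m)\chi'_b(m)}{m^{2s}} .
    \end{gather*}
    Fix $b$ and $t$, and consider the part of $\Sigma_{a,b}$ with $m_1<m\le2m_1$. If $m_0\le m_1\le A^2$, then \eqref{eq:HB} bounds the sum of its squared modulus over $a$ by $A^\eps(A+m_1)/m_1\ll A^{1+\eps}/m_0$. If $m_1>A^2$, the classical large sieve gives the bound $O(m_1^{-4/\cL})$. By Minkowski's inequality,
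    \[
        \sum_{a\le2A}|\Sigma_{a,b}|^2\ll\cL^2A^{1+\eps}/m_0 .
    \]
    Now apply Cauchy's inequality in $a$, then in $b$ and $t$, and use Lemma \ref{lem:standard}(b). The first term contributes $\ll\cL\,m_0^{-1/2}(AT)^\eps$. The lemma follows because $\frac7{15}\cdot\frac1{160}>\frac1{350}$.
\end{proof}

\section{From the Series to the Sharp Count}\label{sec:unsmoothing}

We now prove Theorem \ref{thm:towers}, apart from the values of the leading coefficients. The argument is the same for $\cN$ and $\cN^-$.

\subsection{Smoothing}

Fix a smooth function $\rho\ge0$ supported in $[0,1]$ with integral $1$, and put $\kappa(z)=\int\rho(x)e^{zx}dx$. For bounded $\re z$ we have $\kappa(z)=1+O(|z|)$ and $\kappa(z)\ll(1+|z|)^{-J}$. Let $U$ be the power of $2$ in $[X^{3/5},2X^{3/5})$, and put
\[
    \cN_U(Y):=\int\cN(Ye^{x/U})\rho(x)\,dx=\frac1{2\pi i}\int_{(2)}\Phi(s)\kappa(s/U)Y^s\frac{ds}s .
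\]
Since $\cN$ is nondecreasing,
\begin{equation}\label{eq:sandwich}
    \cN_U(Xe^{-1/U})\le\cN(X)\le\cN_U(X).
\end{equation}

By Lemma \ref{lem:standard}(a), the series $F_{\tau,\tau'}$ converge absolutely and locally uniformly for $\sigma>\frac12$, away from a simple pole at $s=1$. They grow polynomially in $t$. The pole comes from the terms $\alpha=1$ in \eqref{eq:poisson}. For $\Phi$, the residue of \eqref{eq:poisson} is $2^{-r_2(k)}\Res_{s=1}\zeta_k(s)/\zeta_k(2)$ \cite{CDO02}. For $\Phi^-$, the table in Proposition \ref{prop:series} multiplies this by $\frac12$ if $k$ is real and by $0$ otherwise. So the residues of $\Phi$ and $\Phi^-$ are $2C$ and $2C^-$.

Move the contour to $\sigma=\sigma_0$, passing the residue $2CY+O(Y/U)$. We will show, for each pair of types and for $Y\asymp X$, that
\begin{equation}\label{eq:goal}
    \frac1{2\pi i}\int_{(\sigma_0)}F(s)\kappa(s/U)Y^s\frac{ds}s=\Res_{s=1/2}\Pi(s)\frac{Y^s}s+O(X^{1/2}\cE).
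\end{equation}
Each $w_{\tau,\tau'}$ is a polynomial in $2^{-s}$, and $X/U\ll X^{2/5}$. So \eqref{eq:sandwich} and \eqref{eq:goal} give the expansion in Theorem \ref{thm:towers}, with $\cP$ or $\cP^-$ defined by
\begin{equation}\label{eq:defP}
    X^{1/2}\cP(\log X)=\Res_{s=1/2}\ \frac{X^s}s\sum_{\tau,\tau'}w_{\tau,\tau'}(s)\Pi_{\tau,\tau'}(s).
\end{equation}
This polynomial is real and does not depend on $X$, $Q$ or $\eta$. Its degree is at most $2$, by Lemma \ref{lem:polar}(c).

For each pair $(A,B)$ put $H=\max\{A,B,Q\}$ and $T_0=\min\{H^8,U\}\ge Q^8$. We write $F_{A,B}\,\kappa(s/U)$ as
\begin{equation}\label{eq:four}
    F_{A,B}\big(\kappa(s/U)-\kappa(s/T_0)\big)+\cR_{A,B}\,\kappa(s/T_0)+\Pi_{A,B}\big(\kappa(s/T_0)-1\big)+\Pi_{A,B}
\end{equation}
and estimate the contribution of each term to \eqref{eq:goal}. Throughout, $Y^{\sigma_0}\ll X^{1/2}$.

\subsection{The high frequencies}

The first term of \eqref{eq:four} is the sum of $F_{A,B}(s)\big(\kappa(s/2T)-\kappa(s/T)\big)$ over the powers of two $T$ with $H^8\le T<U$. Write $G(2s,\chi_a\chi'_b)=\sum_mg(m)m^{-2s}$, where $|g(m)|$ is at most the divisor function $d(m)$. Split this series at $m=T^{1/4}$.

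For $m\le T^{1/4}$ we keep the twist by $Y^{it}$. Put $y=Y/(abm)^2$, so that $y\gg X/T\gg X^{2/5}$ while $ab\ll T^{1/4}\ll X^{3/20}$. Let $\Delta(y)$ be the left side of \eqref{eq:FI} for $\chi_a,\chi'_b$. Then
\[
    \frac1{2\pi i}\int_{(\sigma_0)}L(s,\chi_a)L(s,\chi'_b)\kappa(s/T)y^s\frac{ds}s=\int\Delta(ye^{x/T})\rho(x)\,dx\ll(ab)^{1/3}y^{1/3+\eps},
\]
and the same holds with $2T$. Summing over $a,b\le2H$ and $m\le T^{1/4}$ gives
\[
    \ll X^{1/3+\eps}H^{4/3}T^{1/12}\le X^{1/3+\eps}U^{1/4}\ll X^{29/60+\eps}.
\]
There are $O(\cL^3)$ triples $(A,B,T)$, so the total is $O(X^{1/2-1/70})$.

Let $G_>(s)$ be the part of the series with $m>T^{1/4}$. For $T'\ge T$, \eqref{eq:MVT} gives $\|G_>\|_{T'}\ll\cL^2T^{-1/8+\eps}$. By H\"older's inequality and Lemma \ref{lem:standard}(c),
\[
    \frac1{T'}\int_{-T'}^{T'}|L(s,\chi_a)L(s,\chi'_b)G_>(s)|\,dt\ll\cL^2H^{1/2}T^{-1/8}T'^{\eps}.
\]
We also have $|\kappa(s/2T)-\kappa(s/T)|/|s|\ll T^{-1}(1+|t|/T)^{-J}$ and $\sum_{a\asymp A,\,b\asymp B}(ab)^{-1}\ll1$. So these terms contribute $\ll X^{1/2}\cL^2H^{1/2}T^{-1/8+\eps}$. Summing over $T\ge H^8$ and then over $A,B$ gives $O(X^{1/2}\cL^2Q^{-1/3})$.

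\subsection{The large conductors}

Suppose $\max\{A,B\}>Q$. Split the range of $t$ dyadically and use Lemma \ref{lem:remainder} with $T_0\le H^8$. The second term of \eqref{eq:four} contributes $\ll X^{1/2}\cL^3H^{-1/350+\eps}$. The sum over all such $A,B$ is $O(X^{1/2}\cL^3Q^{-1/400})$.

For the third term we use $\kappa(s/T_0)-1\ll|s|Q^{-8}$ and Lemma \ref{lem:polar}(b). Summed over all $A,B$, it contributes $O(X^{1/2}\cL^5Q^{-8})$.

\subsection{The main term}

What is left is the integral over $\sigma=\sigma_0$ of $\Psi(s)Y^s/s$, where
\[
    \Psi(s):=\Pi(s)+\kappa(s/Q^8)\sum_{A,B\le Q}\cR_{A,B}(s).
\]
Consider the rectangle $\frac12-\eta\le\sigma\le\sigma_0$, $|t|\le Q^9$. For $a,b\le2Q$ the conductor of $\chi_a\chi'_b$ is at most $32Q^2\le Q^3$. Since $\eta$ is admissible, the functions $G(2s,\chi_a\chi'_b)\ll Q^2$ and $\zeta_{\rm odd}(2s)^{-1}\ll Q$ are holomorphic in the rectangle. By Lemma \ref{lem:standard}(a) and Lemma \ref{lem:polar}(a), the sum $\sum_{A,B\le Q}\cR_{A,B}$ is holomorphic and $\ll Q^3\ft$ there. So the only possible pole of $\Psi$ in the rectangle is that of $\Pi$ at $s=\frac12$.

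Move the segment $|t|\le Q^9$ to $\sigma=\frac12-\eta$. We pass the residue in \eqref{eq:goal}. On the left edge, Lemma \ref{lem:polar}(c) and $\eta\ge1/Q$ give $\Pi\ll Q^5\ft^{-J}$. Hence this edge contributes $O(Q^{12}X^{1/2-\eta})$.

On the rays $\sigma=\sigma_0$, $|t|\ge Q^9$ we have $G\ll\cL^2$, and so $\sum_{A,B\le Q}\cR_{A,B}\ll\cL^5Q\,\ft$. On these rays and on the horizontal edges, $\kappa(s/Q^8)\ll\ft^{-J}$ and $\Pi\ll(\cL^5+Q)\ft^{-J}$. Together they contribute $O(X^{1/2}\cL^5Q^{-1})$. This proves \eqref{eq:goal}.

\section{The Leading Coefficients}\label{sec:constants}

It remains to evaluate the top coefficients in \eqref{eq:defP}. Put $v=s-\frac12$, so that $\zeta_{\rm odd}(2s)^{-1}\sim4v$. The terms of \eqref{eq:Pi} that contain $E_\infty$ or $E'_\infty$ give at most a simple pole of $\Pi$. They affect only the constant terms of $\cP$ and $\cP^-$.

By \eqref{eq:r}, for $(m,\ell)=1$ the residue of $r$ at $\frac12$ is
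\[
    \fr=\frac1{4\pi^2(1-\tau(2)2^{-1/2})}\prod_{p\mid\ell}\frac{p-1}{p(p+1)}\prod_{p\mid m}\frac{\sqrt p}{p+1}\prod_{p\nmid2m\ell}\left(1-\frac1{p(p+1)}\right).
\]
We have the identities
\[
    \left(1-\frac1{p(p+1)}\right)^2-\frac1{(p+1)^2}-\frac{(p-1)^2}{p^2(p+1)^2}=\frac{(p+3)(p-1)}{(p+1)^2}
\]
and $\prod_{p>2}(p+3)(p-1)(p+1)^{-2}=\pi^4\fS/20$. Hence
\begin{equation}\label{eq:euler}
    (1-\tau(2)2^{-1/2})(1-\tau'(2)2^{-1/2})\sum_{m,\ell}\frac{\mu(m)\mu(\ell)}m\,\fr\fr'=\frac{\fS}{320}.
\end{equation}

\subsection{All towers}

By \eqref{eq:Minf},
\begin{equation}\label{eq:Mpole}
    M_\infty(s)\sim\frac{\fr}{2v^2}-\frac{\fr}{3v^2}=\frac{\fr}{6v^2}.
\end{equation}
In Proposition \ref{prop:series} the four values of $\omega_\infty$ sum to $2$, and the values of $\omega_2$ at $s=\frac12$ sum to $23$. By \eqref{eq:euler},
\[
    \sum_{\tau,\tau'}w_{\tau,\tau'}\Pi_{\tau,\tau'}\sim\frac12\cdot2\cdot23\cdot4v\cdot\frac{\fS}{320}\cdot\frac1{36v^4}=\frac{23\fS}{2880\,v^3}.
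\]
The residue of $v^{-3}X^s/s$ is asymptotic to $X^{1/2}(\log X)^2$. So $\cP$ has leading coefficient $\frac{23}{2880}\fS$.

\subsection{Negative towers}

Fix the classes $\xi$ and $\xi'$, and let a subscript $\pm$ denote the sign of a type. The functions $r$ and $w/\omega_\infty$ do not depend on the signs. The sign enters $M_\infty$ only through $\gamma$, and
\[
    \gamma_+(s)-\gamma_-(s)\sim\left(\frac{\Gamma'}\Gamma\Big(\frac34\Big)-\frac{\Gamma'}\Gamma\Big(\frac14\Big)\right)v=\pi v .
\]
So \eqref{eq:Minf} gives $M_{\infty,+}-M_{\infty,-}\sim-\pi\fr/(3v)$. Together with \eqref{eq:Mpole} this gives
\[
    M_{\infty,+}M'_{\infty,+}-M_{\infty,-}M'_{\infty,-}\sim-\frac{\pi\fr\fr'}{9v^3}.
\]
The sign pairs $(+,+)$ and $(-,-)$ have weights $\frac12$ and $-\frac12$, and the others have weight $0$. Therefore
\[
    \sum_{\tau,\tau'}w_{\tau,\tau'}\Pi_{\tau,\tau'}\sim\frac12\cdot\frac12\cdot23\cdot4v\cdot\frac{\fS}{320}\cdot\left(-\frac\pi{9v^3}\right)=-\frac{23\pi\fS}{2880\,v^2}.
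\]
The residue of $v^{-2}X^s/s$ is asymptotic to $2X^{1/2}\log X$. So $\cP^-$ has degree $1$ and leading coefficient $-\frac{23\pi}{1440}\fS$. This completes the proof of Theorem \ref{thm:towers}. \qed

\end{document}
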